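\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand*{\F}{\mathbb{F}}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\codim}{codim}

\title{Sharp Size Bounds on Sylvester--Gallai Configurations\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{Sylvester--Gallai configuration} is a finite point set that meets no line in exactly two points.
We prove that, in characteristic $p$, such a configuration of dimension $D$ has at least $(cp)^{D-2}$ points,
for an absolute constant $c>0$. For $p\equiv 1\pmod 3$ there are examples with $9p^{D-2}$ points.
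The main step is a Hirzebruch-type inequality in characteristic $p$, proved by the polynomial method.
\end{abstract}

\section{Introduction}
\paragraph{Sylvester--Gallai configurations.}
Let $S$ be a set of $n$ points in a projective space over a field $\F$. A line is \emph{spanned} if it contains
at least two points of $S$, and $S$ is a \emph{Sylvester--Gallai configuration} if every spanned line contains at least three.
The \emph{dimension} $D$ of $S$ is that of its projective span.
Over $\mathbb{R}$, the Sylvester--Gallai theorem says that $D\leq 1$. Over $\mathbb{C}$, Serre \cite{serre} asked whether $D\leq 2$.
Kelly \cite{kelly} deduced this from Hirzebruch's inequality for line arrangements \cite{hirzebruch}, which rests on the Miyaoka--Yau inequality.
The later proofs and extensions in \cite{eps,bdwy,dsw} are elementary, but they rely on the absolute value on $\mathbb{C}$.

In characteristic $p>2$ the set $\F_p^D$ is a Sylvester--Gallai configuration, so $D$ can be as large as $\log_p n$.
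The problem of bounding $D$ arises in identity testing for depth-three circuits \cite{saxena_seshadhri} and in the study of locally correctable codes \cite{bdss}.
A doubling argument gives $D\leq \log_2 n$ over every field.
Bhattacharyya, Dvir, Saraf and Shpilka \cite{bdss} proved that $D\leq \operatorname{poly}(p)+O(\log_p n)$ over $\F_p$, which is stronger only
when $n$ is exponential in a power of $p$.
At the other extreme, Kelly's theorem can be transferred from $\mathbb{C}$ when $p$ is enormous compared with $n$ (see \cite{grosu}),
and Langer \cite{langer_p} proved a Hirzebruch-type inequality for arrangements that lift modulo $p^2$.
Lewko's recent Szemer\'edi--Trotter theorem in arbitrary fields \cite{lewko} bounds the number of rich lines, but it does not separate lines with two points from lines with three.
Between the two extremes, for instance when $p$ is polynomial in $n$, we know of no earlier bound better than $D=O(\log n)$.

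\paragraph{Our results.}
We determine the largest possible dimension, for all $n$, up to a factor that tends to $1$ as $p$ grows.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every Sylvester--Gallai configuration of dimension $D\geq 2$
over a field of characteristic $p>0$ has at least $(cp)^{D-2}$ points.
\end{theorem}

Thus Kelly's theorem holds for fewer than $cp$ points, and in general $D\leq 2+(1+o(1))\log_p n$ as $p\to\infty$.
The exponent $D-2$ cannot be increased, by Proposition~\ref{prop:example}.

The theorem is derived from an incidence inequality. We represent points by non-zero vectors, and use the word \emph{subspace} for linear subspaces.
The \emph{rank} of $S$ is $r=D+1$. For a spanned line $\ell$ write $m_\ell=\abs{\ell\cap S}$, and put
\[
  I(S)=\sum_{\ell\text{ spanned}} m_\ell,\qquad\qquad \mu(S)=\max_{U\neq 0}\frac{\abs{S\cap U}}{\dim U},
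\]
where $U$ ranges over subspaces. We always have $\mu(S)\geq n/r$, and we call $S$ \emph{balanced} if equality holds.

\begin{theorem}\label{thm:ineq}
Let $S$ be any set of $n$ points, of rank $r$, over a field $\F$. Let $h$ be a positive integer, and assume that $nh\leq p$ if $\F$ has characteristic $p>0$. Then
\begin{equation}\label{eq:general}
  I(S)\geq n^2+n-2\mu(S)\,n-\frac{2n^2}{h}.
\end{equation}
If $S$ is balanced, then
\begin{equation}\label{eq:balanced}
  I(S)\geq \Bigl(1-\frac2r\Bigr)n^2+n-\frac{2(r-1)^3}{r}\cdot\frac{n^2}{h^2}.
\end{equation}
\end{theorem}

A non-collinear planar set is balanced if no line contains more than $2n/3$ of its points. For such a set and $p\geq 4n^2+n$, the choice $h=4n+1$ makes the error in
\eqref{eq:balanced} smaller than $1/3$, and so $I(S)\geq n^2/3+n$. Equivalently, if $t_m$ is the number of lines with exactly $m$ points,
\begin{equation}\label{eq:langer}
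  t_2+\tfrac34 t_3\geq n+\sum_{m\geq 5}\bigl(\tfrac{m^2}{4}-m\bigr)t_m.
\end{equation}
Over $\mathbb{C}$ this is Langer's strengthening \cite{langer} of Hirzebruch's inequality. The limit of \eqref{eq:balanced} as $h\to\infty$ is, over $\mathbb{C}$,
an inequality of de Borbon and Panov \cite{deborbon_panov}. What is new in Theorem~\ref{thm:ineq} is the case of positive characteristic.

\paragraph{Paper organization.}
Section~\ref{sec:simple} shows how Theorem~\ref{thm:ineq} quickly yields a weaker form of Theorem~\ref{thm:main} in dimension $3$.
We prove Theorem~\ref{thm:ineq} in Section~\ref{sec:ineq}, which is independent of the other sections, and Theorem~\ref{thm:main} in Section~\ref{sec:main}.
Section~\ref{sec:gaps} contains the matching construction, a robust variant, and the questions that we leave open.

\section{A weaker bound in dimension 3}\label{sec:simple}
Here we assume Theorem~\ref{thm:ineq} and follow Kelly's argument \cite{kelly}.

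\begin{theorem}\label{thm:weak}
In characteristic $p$, every Sylvester--Gallai configuration of dimension $3$ has at least $\frac12p^{2/3}$ points.
\end{theorem}

For a subspace $W$, let $S/W$ be the set of images of the points of $S\setminus W$ in the quotient by $W$.
The \emph{fibre} of a point of $S/W$ is its preimage in $S\setminus W$. We shall often use the identity
\begin{equation}\label{eq:pairs}
  \sum_{\ell} m_\ell(m_\ell-1)=n(n-1).
\end{equation}

\begin{lemma}\label{lem:quotient}
Let $S$ be a Sylvester--Gallai configuration, and let $W$ be a subspace. Then $S\cap W$ and $S/W$ are Sylvester--Gallai configurations,
and every fibre has more than $\abs{S\cap W}$ points. Moreover, $S$ is balanced.
\end{lemma}
\begin{proof}
The claim about $S\cap W$ is clear. If $a,b\in S\setminus W$ have distinct images, then the line $ab$ misses $W$, so a third point on it has a third image.
The fibre containing $a$ also contains a third point of each line $aw$ with $w\in S\cap W$, and these points are distinct.

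So, adjoining a new point of $S$ to a subspace at least doubles the number of points in it. Hence a $j$-dimensional subspace of the span of $S$, with $j\geq 1$,
contains at most $2^{j-r}n\leq jn/r$ points.
\end{proof}

\begin{lemma}\label{lem:four}
Let $S$ be a Sylvester--Gallai configuration of dimension $3$ with $n$ points, and let $h$ be a positive integer with $nh\leq p$.
Let $a\in S$ and $n_a=\abs{S/a}$. Then every spanned line of $S/a$ has at least four points, and, summing over these lines,
\begin{equation}\label{eq:four}
  \sum_\ell m_\ell(m_\ell-4)\leq \frac{16n_a^2}{h^2}-4n_a.
\end{equation}
\end{lemma}

Theorem~\ref{thm:weak} follows at once. The left side of \eqref{eq:four} is non-negative and $n_a<n/2$, and therefore
\begin{equation}\label{eq:hsmall}
  h^2\leq 2n.
\end{equation}
If $n\leq p$, we may take $h=\lfloor p/n\rfloor\geq p/2n$, which gives $p^2\leq 8n^3$. If $n>p$, there is nothing to prove.

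\begin{proof}[Proof of Lemma~\ref{lem:four}]
By Lemma~\ref{lem:quotient}, each spanned line of $S/a$ has at least three points. Suppose that one has exactly three.
Their fibres can be written as $\{v_i+xa: x\in X_i\}$ for $i=1,2,3$, where $v_1+v_2+v_3=0$ and $X_i\subseteq\F$ has at least two elements.
A line through points of two of these fibres must have its third point in the remaining fibre. Hence $-(X_i+X_j)\subseteq X_k$ whenever $\{i,j,k\}=\{1,2,3\}$.
The three sets therefore have the same size, and $X_1+x=-X_3$ for every $x\in X_2$. It follows that $X_1$ is invariant under a non-zero translation.
So $\abs{X_1}\geq p$, contrary to $n\leq p$.

The set $S/a$ is balanced and has rank $3$. By \eqref{eq:balanced}, we have $3I(S/a)\geq n_a^2+3n_a-16n_a^2/h^2$.
Subtracting this from the identity \eqref{eq:pairs} for $S/a$ gives \eqref{eq:four}.
\end{proof}

\section{Proof of Theorem \ref{thm:ineq}}\label{sec:ineq}
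\paragraph{Proof outline.}
We turn the points into lines in a plane, and ask for a vector of polynomials that has, for each line, a prescribed component vanishing to order $h$ along that line.
We then estimate the number of solutions in two ways.

The lower bound uses the idea with which Bukh and Chao \cite[Section 3]{bukh_chao} obtained the sharp density bound for finite field Kakeya sets;
they trace it to the work of Zhang \cite{zhang} and of Yu and Zhao \cite{yu_zhao} on joints.
The conditions that different lines impose near a common point overlap. One should pay for those of low order just once, by counting monomials at the point,
and pay line by line only for the rest. Here the dividing order at a point on $m$ lines is $mh/2$.
For the upper bound we pass, again as in \cite{bukh_chao}, to the homogeneous part of top degree, which sees only the directions of the lines.
The resulting problem in one variable is handled by a Wronskian, much as in the subspace designs of Guruswami and Kopparty \cite{guruswami_kopparty}.

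The solutions form a version of Ziegler's module of derivations of a multiarrangement \cite{ziegler}.
Related comparisons of such a module with its localizations and with its restriction to a line appear in \cite{atw,yoshinaga}.
The whole argument may be viewed as an elementary substitute for the Bogomolov--Gieseker inequality used in \cite{deborbon_panov}.

\paragraph{Vanishing along the dual lines.}
Extending the field changes neither $I(S)$ nor $\mu(S)$, so we assume that $\F$ is infinite. Let $u_1,\dotsc,u_n$ represent the points of $S$ and span $\F^r$.
Apply a generic linear map from $\F^r$ to the space of polynomials of degree at most $1$ in $x,y$. After rescaling, the image of $u_i$ is
\[
  L_i=y-\tau_ix-\sigma_i .
\]
By genericity, the slopes $\tau_i$ are distinct, and three of the $L_i$ are linearly dependent only if the corresponding $u_i$ are.
So the points $z$ at which the lines $L_i=0$ cross correspond bijectively to the spanned lines of $S$.
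Let $m_z$ be the number of these lines through $z$. The corresponding vectors $u_i$ span a two-dimensional subspace $U_z$.

Let $V_t$ be the space of $r$-tuples of polynomials in $\F[x,y]$ of degree at most $t$, so that $\dim V_t=r\binom{t+2}{2}$. Define
\[
  M_t=\{\theta\in V_t : L_i^h\text{ divides }u_i\cdot\theta\text{ for every }i\},
\]
where the dot denotes the standard bilinear form.

\begin{lemma}\label{lem:codim}
For all sufficiently large $t$, the codimension of $M_t$ in $V_t$ satisfies
\[
  \codim M_t\leq nh(t+1)-n\binom h2-\frac{h^2}{4}\sum_z m_z(m_z-2).
\]
\end{lemma}
\begin{proof}
Put $k_z=\lfloor m_zh/2\rfloor$, and note that $k_z\geq h$. First require, for every crossing $z$ and every $u\in U_z$, that $u\cdot\theta$ vanish to order $k_z$ at $z$.
This amounts to at most $2\binom{k_z+1}{2}$ linear conditions for each $z$.

Suppose that $\theta$ satisfies these conditions, and expand $u_i\cdot\theta=\sum_j g_{ij}(x)L_i^j$. Let $j<h$. The polynomial $g_{ij}$ has degree at most $t-j$.
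It vanishes to order at least $k_z-j$ at the $x$-coordinate of each crossing $z$ on the line $L_i=0$, and these coordinates are distinct.
For large $t$ we can therefore force $g_{ij}=0$ by
\[
  t-j+1-\sum_{z:\,L_i(z)=0}(k_z-j)
\]
further conditions. Doing so for all $i$ and all $j<h$ puts $\theta$ in $M_t$. Adding up, we obtain
\[
  \codim M_t\leq nh(t+1)-n\binom h2+\sum_z\left(k_z(k_z+1-m_zh)+m_z\binom h2\right).
\]
For either parity of $m_zh$ we have $k_z(k_z+1-m_zh)\leq m_zh/2-m_z^2h^2/4$. Hence the summand is at most $-h^2m_z(m_z-2)/4$.
\end{proof}

\paragraph{The top-degree part.}
Consider the $\F[y]$-module
\[
  N=\{\eta\in\F[y]^r : (y-\tau_i)^h\text{ divides }u_i\cdot\eta\text{ for every }i\},
\]
and let $N_s$ consist of its elements of degree at most $s$. By the Chinese remainder theorem, $N$ has codimension $nh$ in $\F[y]^r$, and so it is free of rank $r$.
Choose a basis $\eta_1,\dotsc,\eta_r$ whose degrees $d_1\leq\dotsb\leq d_r$ have the least possible sum.
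The leading coefficient vectors of the $\eta_k$ are linearly independent, since a dependency would let us lower one of the degrees. It follows that
\begin{equation}\label{eq:exponents}
  \dim N_s=\sum_{k=1}^r\max(s+1-d_k,0),\qquad\text{and hence}\qquad \sum_{k=1}^r d_k=nh.
\end{equation}

\begin{lemma}\label{lem:top}
We have $I(S)\geq n^2+n-\frac{2}{h^2}\sum_k d_k^2$.
\end{lemma}
\begin{proof}
Let $\theta\in M_t$ have degree $s$, and let $\theta_s$ be its homogeneous part of that degree. Then $(y-\tau_ix)^h$ divides $u_i\cdot\theta_s$ for every $i$.
So $\theta_s(1,y)$ lies in $N_s$, and it determines $\theta_s$. By \eqref{eq:exponents}, for large $t$,
\[
  \dim M_t\leq\sum_{s=0}^t\dim N_s=\sum_k\binom{t+2-d_k}{2}=\dim V_t-\Bigl(t+\frac32\Bigr)nh+\frac12\sum_k d_k^2 .
\]
When we compare this with Lemma~\ref{lem:codim}, the terms involving $t$ cancel, leaving
\[
  \frac{nh^2}{2}+\frac{h^2}{4}\sum_z m_z(m_z-2)\leq\frac12\sum_k d_k^2.
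\]
By \eqref{eq:pairs}, the sum on the left equals $n^2-n-I(S)$.
\end{proof}

It remains to show that no $d_k$ is too large. This is the only place where the characteristic matters.

\begin{lemma}\label{lem:wronskian}
We have $d_r\leq\mu(S)h+\beta$, where $\beta=n(r-1)/r$.
\end{lemma}
\begin{proof}
Let $B$ be the matrix with columns $\eta_1,\dotsc,\eta_r$, and let $\varphi\in\F(y)^r$ be the last row of $B^{-1}$.
We can write $B=B_0\operatorname{diag}(y^{d_1},\dotsc,y^{d_r})$ with $B_0$ regular and invertible at infinity.
So the entries of $\varphi$ vanish to order at least $d_r\geq1$ at infinity.

Next we locate the poles of $\varphi$, using that $\varphi\cdot\eta$ is a polynomial for every $\eta\in N$. Put $\Delta=\prod_i(y-\tau_i)^h$.
Since $\Delta\F[y]^r\subseteq N$, the vector $\Delta\varphi$ has polynomial entries. If $w\in\F^r$ satisfies $u_i\cdot w=0$, then $\Delta w/(y-\tau_i)^h\in N$,
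and so $\varphi\cdot w$ has no pole at $\tau_i$. Thus all the polar coefficients of $\varphi$ at $\tau_i$ are multiples of $u_i$.

Let $U\subseteq\F^r$ be the span of the coefficient vectors of $\Delta\varphi$, and let $j=\dim U$.
The functions $\varphi\cdot w$ with $w\in\F^r$ form a $j$-dimensional space $E$ over $\F$. Each non-zero element of $E$ vanishes at infinity
to an order between $d_r$ and $\deg\Delta=nh$. Choose a basis $f_1,\dotsc,f_j$ of $E$ whose orders $e_1<\dotsb<e_j$ are distinct, and form the Wronskian
\[
  R=\det\Bigl(\frac{d^{\,b-1}f_a}{dy^{\,b-1}}\Bigr)_{a,b=1}^j .
\]
Its expansion at infinity starts with a non-zero multiple of $\prod_{a<b}(e_a-e_b)\,y^{-e_1-\dotsb-e_j-\binom j2}$.
The product is non-zero in $\F$, because $0<e_b-e_a<nh$. Hence $R\neq0$, and $R$ vanishes to order at least $jd_r$ at infinity.

If $u_i\notin U$, then $\varphi$ has no pole at $\tau_i$, and neither does $R$. If $u_i\in U$, then $E$ has a basis in which all functions but one are regular at $\tau_i$.
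A change of basis multiplies $R$ by a non-zero constant, so $R$ has a pole of order at most $h+j-1$ there. There are no other poles.
A non-zero rational function has as many zeros as poles, whence
\[
  jd_r\leq\abs{S\cap U}(h+j-1)\leq j\mu(S)h+n(j-1).
\]
The lemma follows, since $j\leq r$.
\end{proof}

We can now finish the proof. By \eqref{eq:exponents} and Lemma~\ref{lem:wronskian}, we have $\sum d_k^2\leq nh\,d_r\leq\mu(S)nh^2+n^2h$.
Substituting this into Lemma~\ref{lem:top} gives \eqref{eq:general}.

Suppose that $S$ is balanced, and write $d_k=nh/r+\delta_k$. Then $\sum\delta_k=0$ and $\delta_k\leq\beta$.
The non-negative numbers $\beta-\delta_k$ add up to $r\beta$, so the sum of their squares is at most $r^2\beta^2$. This means that $\sum\delta_k^2\leq r(r-1)\beta^2$, and so
\[
  \sum_k d_k^2\leq\frac{n^2h^2}{r}+\frac{(r-1)^3n^2}{r}.
\]
Lemma~\ref{lem:top} now gives \eqref{eq:balanced}.\qed

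\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
\paragraph{Proof outline.}
We first raise the bound of Theorem~\ref{thm:weak} to order $p$. A smaller configuration would nearly attain equality in Theorem~\ref{thm:ineq}, and so would its projections.
This forces almost every plane to carry the Hesse configuration of nine points, and we show that these planes cannot fit together.
In higher dimensions we then find a hyperplane that contains only an $O(1/p)$ fraction of the points, and use induction.

\begin{proposition}\label{prop:three}
There is an absolute constant $h_0$ such that, in characteristic $p$, every Sylvester--Gallai configuration of dimension $3$ has more than $p/h_0$ points.
\end{proposition}

Until this is proved, $S$ denotes a Sylvester--Gallai configuration of dimension $3$ with $n$ points, and $h$ is a positive integer with $nh\leq p$.
All implied constants are absolute.

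\paragraph{Hesse planes.}
\begin{definition}
A triple of points of $S$ is a \emph{Hesse triple} if it spans a plane, and this plane contains exactly nine points of $S$.
\end{definition}

\begin{lemma}\label{lem:most}
All but $O(n^3/h^2)$ of the triples $(a,b,c)\in S^3$ are Hesse triples.
\end{lemma}
\begin{proof}
Call a line \emph{long} if it contains at least four points of $S$. Since $S$ is balanced of rank $4$, the relations \eqref{eq:balanced} and \eqref{eq:pairs} give
$\sum m_\ell(m_\ell-3)\leq27n^2/h^2$. As all the terms are non-negative, only $O(n^2/h^2)$ ordered pairs of distinct points lie on long lines.
In the same way, \eqref{eq:four} shows that only $O(n^2/h^2)$ ordered pairs of distinct points of $S/a$ lie on lines with five or more points.
Note also that $n^2=O(n^3/h^2)$, by \eqref{eq:hsmall}.

Discard the $O(n^3/h^2)$ triples in which $a\in\{b,c\}$, or one of the lines $ab$, $ac$ is long.
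For the other triples, the images $\bar b,\bar c\in S/a$ have fibres of size two, so at most four triples give the same $(a,\bar b,\bar c)$.
Discard the $O(n^3/h^2)$ triples in which $\bar b=\bar c$, or the line $\bar b\bar c$ has five or more points. Now this line has exactly four points.

Finally, discard the triple if one of these four points is the image of a long line through $a$. Given $a$ and the long line, there are $O(n)$ choices for $(\bar b,\bar c)$.
So this too removes $O(n^3/h^2)$ triples. For each remaining triple, the plane $abc$ contains $1+4\cdot2=9$ points.
\end{proof}

Consider the plane of a Hesse triple. By Lemma~\ref{lem:four}, each of its nine points lies on at least four spanned lines within it, and each such line contains at least two further points.
So every spanned line in the plane has exactly three points. The only Steiner triple system on nine points is the affine plane of order $3$.
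We may therefore label the points by $\F_3^2$ in such a way that the third point on the line through the labels $x$ and $y$ has label $-x-y$.

If the vectors $a,b$ represent two points on a three-point line, let $a\circ b$ be the third point. Define the non-zero scalar $[a,b]$ by requiring that
$b-[a,b]a$ represent $a\circ b$. Then $[b,a]=1/[a,b]$. For a Hesse triple, put
\[
  T(a,b,c)=[a,b][b,c][c,a].
\]
This number does not depend on the representing vectors. It is unchanged by a cyclic shift of its arguments, and is inverted by a transposition.

\begin{lemma}\label{lem:hesse}
Let $(a,b,c)$ be a Hesse triple, and let $T=T(a,b,c)$.
\begin{itemize}
\item[(i)] If $e=\lambda b+\nu c$ represents $b\circ c$, then $[a,e]=\lambda[a,b]+\nu[a,c]$.
\item[(ii)] We have $T+1/T=1$.
\end{itemize}
\end{lemma}
\begin{proof}
The map $x\mapsto a\circ x$ is affine in terms of the labels, so the points $a\circ b$, $a\circ c$ and $a\circ e$ are collinear.
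Thus $e-[a,e]a$ is a linear combination of $b-[a,b]a$ and $c-[a,c]a$. The coefficients must be $\lambda$ and $\nu$, and comparing the multiples of $a$ proves (i).

Applying (i) to the triple $(c,a,b)$, we find that
\[
  \bigl[c,\,b-[a,b]a\bigr]=[c,b]-[a,b][c,a]=[c,b](1-T).
\]
So, modulo $a$, the point $c\circ(a\circ b)$ is represented by $b-[c,b](1-T)c$. By symmetry, $b\circ(a\circ c)$ is represented modulo $a$ by $c-[b,c](1-1/T)b$.
The labels of these two points are $a+b-c$ and $a-b+c$, so they are collinear with $a$. Hence the two vectors are proportional.
This says that $(1-T)(1-1/T)=1$, which is (ii).
\end{proof}

\begin{lemma}\label{lem:exchange}
Suppose that every three of the points $a,b,c,d$ form a Hesse triple, and that $(a\circ b,c,d)$ is a Hesse triple too. Then $T(a,c,d)=T(b,c,d)$.
\end{lemma}
\begin{proof}
Scale $a$ and $b$ so that $e=a+b$ represents $a\circ b$. For $x\in\{a,b,e\}$ put $T_x=T(x,c,d)$, so that $T_x[c,x]=[c,d][d,x]$.
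By Lemma~\ref{lem:hesse}(i), we have $[c,e]=[c,a]+[c,b]$ and $[d,e]=[d,a]+[d,b]$. Therefore
\[
  T_a[c,a]+T_b[c,b]=T_e\bigl([c,a]+[c,b]\bigr).
\]
By Lemma~\ref{lem:hesse}(ii), the numbers $T_a,T_b,T_e$ are roots of the same quadratic, so two of them are equal.
As $[c,a]$, $[c,b]$ and their sum are non-zero, all three are equal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
Suppose that $nh\leq p$, where $h$ is a large absolute constant. By Lemma~\ref{lem:most}, only $O(n^4/h^2)$ quadruples $(a,b,c,d)\in S^4$ contain a triple that is not Hesse.
Among the others, $(a\circ b,c,d)$ fails to be Hesse for only $O(n^4/h^2)$, because this triple and $b$ determine the quadruple.
The same holds for $(a\circ d,b,c)$ and for $(b\circ d,a,c)$. So there is a quadruple for which all seven triples are Hesse.
Three applications of Lemma~\ref{lem:exchange}, together with cyclic shifts, give
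\[
  T(a,b,c)=T(d,b,c)=T(d,a,c)=T(b,a,c)=1/T(a,b,c).
\]
Thus $T(a,b,c)=\pm1$, and Lemma~\ref{lem:hesse}(ii) becomes $\pm2=1$. This is impossible, as $p\geq h>3$.
\end{proof}

\paragraph{Points on many lines.}
We need the following weak form of Beck's theorem.

\begin{lemma}\label{lem:beck}
Let $Q$ be a Sylvester--Gallai configuration of dimension at least $2$, and let $t$ be an integer with $6\leq t\leq\abs{Q}$ and $24t\leq p$.
Then at least $t/8$ points of $Q$ lie on at least $t/8$ spanned lines each.
\end{lemma}
\begin{proof}
We first find a $t$-element set $Q'\subseteq Q$ with at most $2t/3$ points on any line. If no line contains more than $2t/3$ points of $Q$, any $t$ points will do.
Otherwise, take $\lceil t/2\rceil$ points on such a line and $\lfloor t/2\rfloor$ points off it. This is possible because, by Lemma~\ref{lem:quotient},
$Q$ has more points off the line than on it.

Now $\mu(Q')\leq t/3$, and \eqref{eq:general} with $h=24$ gives $I(Q')\geq t^2/4$. On the other hand, $I(Q')$ is the sum over the points of $Q'$
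of the number of spanned lines through the point, and each of these numbers is less than $t$. If the lemma failed, the sum would be less than $t^2/8+t^2/8$.
\end{proof}

\paragraph{Induction on the dimension.}
We may assume that $h_0\geq24$, and we set $c=1/(384h_0)$. Theorem~\ref{thm:main} is trivial if $D=2$ or $p<48h_0$.
So, let $p\geq48h_0$, and let $S$ be a Sylvester--Gallai configuration of dimension $D\geq3$ with $n$ points.
Put $t=\lfloor p/h_0\rfloor$ and $k=\lceil t/8\rceil/8$, so that $k\geq3cp$.

Choose a subspace of codimension $4$ spanned by points of $S$. The quotient of $S$ by it has dimension $3$, and so it has more than $t$ points by Proposition~\ref{prop:three}.
By Lemma~\ref{lem:beck}, one of them lies on at least $t/8$ spanned lines. Projecting from that point as well, we obtain a subspace $W$ of codimension $3$,
spanned by points of $S$, such that $\abs{S/W}\geq\lceil t/8\rceil\geq6$.

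By Lemma~\ref{lem:beck} again, at least $k$ points of $S/W$ lie on at least $k$ spanned lines each. One of these points, say $x$, has a fibre of size at most $n/k$.
Let $W'$ be the span of $W$ and this fibre. Since the fibre is larger than $S\cap W$, we have $\abs{S\cap W'}\leq2n/k$.

The spanned lines through $x$ correspond to at least $k$ hyperplanes that contain $W'$ and are spanned by points of $S$.
These hyperplanes are disjoint outside $W'$. So one of them, say $H$, satisfies
\[
  \abs{S\cap H}\leq\frac{3n}{k}\leq\frac{n}{cp}.
\]
The set $S\cap H$ is a Sylvester--Gallai configuration of dimension $D-1$. By induction it has at least $(cp)^{D-3}$ points, and hence $n\geq(cp)^{D-2}$.\qed

\section{Remaining gaps}\label{sec:gaps}
The following simple construction shows that Theorem~\ref{thm:main} is sharp apart from the constant $c$, whose best value we do not know.

\begin{proposition}\label{prop:example}
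If $p\equiv1\pmod3$ and $D\geq2$, then there is a Sylvester--Gallai configuration of dimension $D$ over $\F_p$ with $9p^{D-2}$ points.
\end{proposition}
\begin{proof}
Let $H\subseteq\F_p^3$ consist of the vectors $(0,1,-\zeta)$ with $\zeta^3=1$ and their cyclic shifts. These nine vectors represent the Hesse configuration.
Let $S=H\times\F_p^{D-2}$, which spans $\F_p^{D+1}$. The line through $(v,w)$ and $(v,w')$ contains $p$ points of $S$.
If $v\neq v'$, then some combination $\lambda v+\nu v'$ is a third element of $H$, and $\lambda(v,w)+\nu(v',w')$ is a third point of $S$ on the line through $(v,w)$ and $(v',w')$.
\end{proof}

We have proved the exact inequality \eqref{eq:langer} only for $n$ up to about $\sqrt p/2$. It fails for $n=3p+1$: the union of three concurrent lines in the projective plane
over $\F_p$ has $I(S)=3p^2+3p+3<n^2/3+n$. We do not know where between $\sqrt p$ and $p$ the first failure occurs.

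Call $S$ a \emph{$\delta$-Sylvester--Gallai configuration}, where $0<\delta\leq1$, if every $x\in S$ has at least $\delta n$ \emph{partners}, meaning points $y\in S\setminus\{x\}$
such that the line $xy$ contains a third point of $S$. Over $\mathbb{C}$, these configurations have rank $O(1/\delta)$ by a theorem of Dvir, Saraf and Wigderson \cite{dsw}, which improved on \cite{bdwy}.
The same is true in characteristic $p$ when there are not too many points.

\begin{proposition}\label{prop:robust}
In characteristic $p$, every $\delta$-Sylvester--Gallai configuration with $n\leq\delta p/17$ points has rank at most $8/\delta$.
\end{proposition}
\begin{proof}
Put $\mu=\delta n/8$, and choose a subspace $W$ that maximizes $\abs{S\cap W}-\mu\dim W$. Then $\dim W\leq8/\delta$.
Suppose that $S'=S\setminus W$ is non-empty, and let $t=\abs{S'}$. By maximality, $\abs{S'\cap(U+W)}\leq\mu\dim U$ for every subspace $U$. In particular $\mu(S')\leq\mu$.

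Let $x\in S'$. A line through $x$ that meets $S\cap W$ lies in $x+W$ and contains only one point of $W$. Since $x+W$ contains at most $\mu$ points of $S'$, such lines carry at most $2\mu$ partners of $x$.
So $x$ has at least $6\mu$ partners within $S'$, and it lies on at most $t-1-3\mu$ lines spanned by $S'$. Thus $I(S')\leq t(t-1-3\mu)$.
Comparing this with \eqref{eq:general} for $h=\lceil16/\delta\rceil$ yields $\mu+2\leq2t/h\leq\mu$, a contradiction.
\end{proof}

We do not obtain a robust version of Theorem~\ref{thm:main} for $n$ much larger than $p$, since the induction in Section~\ref{sec:main} needs every section of $S$ to be a Sylvester--Gallai configuration.
It is natural to ask whether the rank of a $\delta$-Sylvester--Gallai configuration is always $O_\delta(1+\log_pn)$.

\end{document}
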